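\documentclass[12pt]{article}
\usepackage[margin=28mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}[theorem]
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}

\begin{document}

\title{\bf\Large Proof of the Clustered Haj\'os Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Haj\'os' conjecture, which is false, asserts that $s$ colors suffice to properly color any graph with no subdivision of $K_{s+1}$. Liu and Wood showed that $4s-5$ colors suffice if monochromatic components of bounded size are allowed. We show that $s$ colors suffice, which is optimal, and that they may be taken from arbitrary lists. Our results are as follows.
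\begin{enumerate}
\item Graphs with no $K_{s+1}$-subdivision are $s$-choosable with bounded clustering.
\item If $s\geq4$ and $H$ can be made planar by deleting $s-3$ vertices, then graphs with no $H$-minor and no $K_{s-1,t}$ subgraph are $s$-choosable with bounded clustering.
\item A minor-closed class is $s$-choosable with bounded clustering if and only if, for some $m$, it contains neither $K_{s,m}$ nor the join of $s-1$ independent vertices with an $m$-vertex path.
\end{enumerate}
The first result contains the list version of the Clustered Hadwiger Conjecture. The third is the list-coloring consequence of a conjecture of Dvo\v{r}\'ak and Norin.
\end{abstract}

\section{Introduction}

Does every graph with no subdivision of $K_{s+1}$ have a proper $s$-coloring? Haj\'os conjectured that it does. The answer is yes for $s\leq3$, by Dirac~\cite{Dirac}, and no for $s\geq6$, by Catlin~\cite{Catlin}. Erd\H{o}s and Fajtlowicz~\cite{EF} showed that $\Omega(s^2/\log s)$ colors can be necessary. Liu and Luo~\cite{LL} recently proved a matching upper bound, improving the $O(s^2)$ bound of~\cite{BT,KS}.

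This paper shows that Haj\'os' number of colors is correct once properness is relaxed. In a vertex coloring, not necessarily proper, a \emph{monochromatic component} is a component of the subgraph induced by one color class. The coloring has \emph{clustering} $\eta$ if no monochromatic component has more than $\eta$ vertices. A graph is \emph{$s$-choosable with clustering $\eta$} if, whenever each vertex is given a list of at least $s$ colors, it has a coloring from these lists with clustering $\eta$. The survey~\cite{Wood} gives background.

Liu and Wood~\cite{LW3} proved that for $s\geq2$, graphs with no $K_{s+1}$-subdivision are $(4s-5)$-colorable with bounded clustering, and that $s$ colors suffice when the treewidth is also bounded. To our knowledge $4s-5$ has remained the best general bound. Our main result is the following.

\begin{theorem}\label{main}
For every $s\in\NN$ there is $\eta\in\NN$ such that every graph with no $K_{s+1}$-subdivision is $s$-choosable with clustering $\eta$.
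\end{theorem}

The number of colors cannot be reduced, even without lists. Indeed, for every $\eta$ some graph of treewidth at most $s-1$ has no $(s-1)$-coloring with clustering $\eta$~\cite{Wood}, and such a graph has no $K_{s+1}$-subdivision.

\begin{corollary}\label{hadwiger}
For every $s\in\NN$ there is $\eta\in\NN$ such that every graph with no $K_{s+1}$-minor is $s$-choosable with clustering $\eta$.
\end{corollary}

Without lists, Corollary~\ref{hadwiger} is the Clustered Hadwiger Conjecture, which was raised in~\cite{EKKOS} and proved by Dujmovi\'c, Esperet, Morin and Wood~\cite{DEMW}. The list version was announced by Dvo\v{r}\'ak and Norin~\cite{DN} in 2017, but we know of no written proof. Our argument uses neither of these results.

The proof of Theorem~\ref{main} has two halves. The first converts an excluded subdivision into an excluded minor. A graph is \emph{$a$-apex} if deleting at most $a$ vertices makes it planar.

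\begin{theorem}\label{connected}
For every $s\geq4$ there is an $(s-3)$-apex graph $H$ such that every $s$-connected graph with an $H$-minor contains a $K_{s+1}$-subdivision.
\end{theorem}

The number $s-3$ is optimal, as one sees by adding $s-4$ dominating vertices to $4$-connected planar graphs. The second half colors graphs that exclude such a minor. As in~\cite{LW3}, a subdivision is an \emph{almost $(\leq1)$-subdivision} if all edges but at most one are subdivided at most once.

\begin{theorem}\label{apex}
For all $s,t\in\NN$ with $s\geq4$ and every $(s-3)$-apex graph $H$, there is $\eta\in\NN$ such that a graph with no $H$-minor is $s$-choosable with clustering $\eta$ whenever it has
\begin{enumerate}
\item[(a)] no $K_{s-1,t}$ subgraph, or
\item[(b)] no almost $(\leq1)$-subdivision of $K_{s+1}$.
\end{enumerate}
\end{theorem}

Liu and Wood~\cite{LW2,LW3} proved both parts for planar $H$. For arbitrary $H$ they obtained $s+1$ colors without lists, and we do not improve that statement. Part (a) for $1$-apex $H$ and without lists is in~\cite{DEMW}.

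The method also determines the optimal list size for every minor-closed class. Let $I_a+P_m$ be the join of $a$ independent vertices and an $m$-vertex path.

\begin{theorem}\label{classes}
Let $s\in\NN$ and let $\G$ be a minor-closed class. There is $\eta$ such that every graph in $\G$ is $s$-choosable with clustering $\eta$ if and only if $K_{s,m}\notin\G$ and $I_{s-1}+P_m\notin\G$ for some $m$.
\end{theorem}

Dvo\v{r}\'ak and Norin~\cite{DN} proved that the condition is necessary, and that it is sufficient for classes of bounded treewidth. They conjectured that it always yields small ``islands''. That conjecture would imply Theorem~\ref{classes}, and we do not prove it. Sufficiency without lists is in~\cite{DEMW}.

Several ingredients come from earlier work. From Liu and Wood~\cite{LW2,LW3} we take the reduction to graphs with no $K_{s-1,t}$ subgraph, and the method of coloring in rounds while blocking one color at a time. Islands are due to Esperet and Ochem~\cite{EO}, and we find them as in~\cite{DN}. The idea of splitting off small separations and then layering the pieces of the Dvo\v{r}\'ak--Thomas structure theorem~\cite{DT} comes from~\cite{DEMW}. Our treatment of clique minors builds on Grohe and Marx~\cite{GM} and Liu and Thomas~\cite{LT}.

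Besides Theorem~\ref{connected}, the main new idea is to give vertices weights that decay exponentially with their depth in the layering. The graph then has a tree-decomposition whose bags have bounded weight. Moreover, a set of bounded weight can be enlarged, at the cost of a constant factor in weight, so that islands are available in the deep part of the graph outside it. This allows the method of rounds and the method of islands to run together. We make no attempt to estimate $\eta$.

Section~\ref{sec:prelim} reduces the problem to nearly $s$-connected graphs. Section~\ref{sec:sub} proves Theorem~\ref{connected}. Section~\ref{sec:depth} constructs the depth function, Section~\ref{sec:color} uses it to color, and Section~\ref{sec:end} deduces the remaining theorems.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple. We write $\NN=\{1,2,\dots\}$, $\NN_0=\NN\cup\{0\}$ and $[n]=\{1,\dots,n\}$. For $X\subseteq V(G)$, let $N(X)$ be the set of vertices outside $X$ with a neighbor in $X$, and let $e(X)$ be the number of edges of $G[X]$. For disjoint $X$ and $X'$, let $e(X,X')$ be the number of edges between them. We identify components with their vertex sets.

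A \emph{tree-decomposition} of $G$ consists of a tree $T$ and \emph{bags} $B_x\subseteq V(G)$ for $x\in V(T)$, such that every edge lies in a bag, and the bags containing any given vertex form a non-empty subtree. The sets $B_x\cap B_y$ with $xy\in E(T)$ are the \emph{adhesion sets at $x$}. A \emph{model} of $H$ in $G$ assigns disjoint connected \emph{branch sets} to the vertices of $H$, so that adjacent vertices get adjacent sets.

An \emph{$s$-fan} with \emph{center} $v$ is a union of $s$ non-trivial paths that start at $v$ and are otherwise disjoint. Their last vertices are the \emph{ends} of the fan. By Menger's theorem, if $v\notin X$, then either some $s$-fan with center $v$ meets $X$ exactly in its ends, or some set of at most $s-1$ vertices other than $v$ meets every path from $v$ to $X$.

\subsection{Tight Pairs}

Fix $s\in\NN$, and let $Y\subseteq V(G)$ with $|Y|\leq s-1$. The pair $(G,Y)$ is \emph{tight} if $|N(X)|\geq s$ for every non-empty proper subset $X$ of $V(G)-Y$. For example, $(G,Y)$ is tight if $G$ is $s$-connected and $|Y|=s-1$.

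The pair $(G,Y)$ is \emph{$\eta$-extendable} if the following holds for every coloring of $Y$ and all lists of size at least $s$: the graph $G-Y$ can be colored from the lists with clustering $\eta$, so that no vertex receives the color of one of its neighbors in $Y$.

\begin{lemma}\label{reduce}
Let $\G$ be closed under taking induced subgraphs. If every tight pair $(G,Y)$ with $G\in\G$ is $\eta$-extendable, then every graph in $\G$ is $s$-choosable with clustering $\eta$.
\end{lemma}

\begin{proof}
Let $G\in\G$ be non-empty. Choose a minimal non-empty set $X\subseteq V(G)$ with $|N(X)|\leq s-1$; it exists since $N(V(G))=\emptyset$. Then $(G[X\cup N(X)],N(X))$ is tight. Color $G-X$ by induction, and extend the coloring of $N(X)$ to $X$. No edge leaving $X$ is monochromatic, so the clustering is $\eta$.
\end{proof}

\begin{lemma}\label{bipartite}
Let $s\geq4$, and let $(G,Y)$ be a tight pair such that $G$ has a $K_{s-1,t}$ subgraph.
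\begin{enumerate}
\item[(a)] If $t\geq s^2$, then $G$ contains an almost $(\leq1)$-subdivision of $K_{s+1}$.
\item[(b)] If $m\geq3$ and $t\geq sm^2$, then $K_{s,m}$ or $I_{s-1}+P_m$ is a minor of $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P$ and $Q$ be the sides of the subgraph, with $|P|=s-1$. By tightness, each component of $G-P$ meets $Y$ or equals $V(G)-Y$. So there are at most $s$ components, and one of them, $C$, contains at least $t/s$ vertices of $Q$.

(a) Take a shortest path in $C$ between two distinct vertices of $Q$. Use its ends and the vertices of $P$ as branch vertices. Join the pairs in $P$ through $\binom{s-1}{2}$ further vertices of $Q$.

(b) Contract $C$ onto a connected graph with vertex set $Q\cap C$. A spanning tree of this graph has at least $m^2$ vertices, so it has an $m$-vertex path or at least $m$ leaves. A path gives $I_{s-1}+P_m$. Otherwise, contracting the non-leaves to one vertex gives $K_{s,m}$.
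\end{proof}

\subsection{Islands}

We use the following consequence of the separator theorem~\cite{AST,LiptonTarjan}; see~\cite{DN}. For every graph $H$ there is $\eta_0$ such that every $n$-vertex graph with no $H$-minor has a set of at most $n/20$ vertices whose deletion leaves components with at most $\eta_0$ vertices. The next proof follows~\cite{DN}.

\begin{lemma}\label{island}
Let $F$ have no $H$-minor, and let $d:V(F)\to\NN_0$ satisfy
\[
e(S)+\sum_{v\in S}d(v)\leq\tfrac{15}{4}|S|\quad\text{for all }S\subseteq V(F).
\]
If each vertex $v$ has a list of at least $4-d(v)$ colors, then $F$ can be colored from the lists with clustering $\eta_0$.
\end{lemma}

\begin{proof}
Use induction on $n=|V(F)|$, and assume $n\geq1$. For $I\subseteq V(F)$, let $f(I)$ be $\sum_{v\in I}d(v)$ plus the number of edges with at least one end in $I$. Delete at most $n/20$ vertices as above. The sum of $f$ over the remaining components is at most $\frac{15}{4}n<4\cdot\frac{19}{20}n$. So some set $I$ with $|I|\leq\eta_0$ has $f(I)<4|I|$.

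Take $I$ minimal. Then $I\neq\emptyset$, and every $v\in I$ satisfies
\[
d(v)+|N(v)-I|=f(I)-f(I-v)\leq3.
\]
Color $F-I$ by induction, and give each $v\in I$ a color from its list that is not used on $N(v)-I$.
\end{proof}

\section{Excluding Subdivisions}\label{sec:sub}

From now until Section~\ref{sec:end}, fix $s\geq4$. All our subdivisions are assembled in the following way.

\begin{lemma}\label{assemble}
Let $Z_0\subseteq V(G)$ with $a:=|Z_0|\leq s$. Suppose that $G$ contains $s^2$ $s$-fans, each having all of $Z_0$ among its ends, and pairwise disjoint outside $Z_0$. Suppose that for some $s+1-a$ of these fans, every two are joined by a path between ends not in $Z_0$, where these paths are pairwise disjoint and have no internal vertex in any of the $s^2$ fans. Then $G$ contains a $K_{s+1}$-subdivision.
\end{lemma}

\begin{proof}
The branch vertices are the vertices of $Z_0$ and the centers of the $s+1-a$ fans. These fans and the given paths join every pair that includes a center. Join each pair in $Z_0$ through a different one of the other fans, which is possible since $s+1-a+\binom a2\leq s^2$.
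\end{proof}

\subsection{Clique Minors}

Fix a model of $K_n$ in $G$. For $Z\subseteq V(G)$ with $|Z|<n$, let $\beta(Z)$ be the component of $G-Z$ that contains the branch sets disjoint from $Z$. Since $\beta(Z_1)$ is connected and contains a branch set,
\begin{equation}\label{beta}
\beta(Z_1)\cap Z_2=\emptyset\quad\text{implies}\quad\beta(Z_1)\subseteq\beta(Z_2).
\end{equation}
In particular, this applies when $Z_2\subseteq Z_1$. Call $Z$ a \emph{$d$-cover} if for every vertex $v\notin Z$ there is a set $S$ with $|S|\leq d$, $v\notin S$ and $v\notin\beta(Z\cup S)$. Supersets of $d$-covers are $d$-covers, and there is no $0$-cover.

\begin{theorem}[Liu and Thomas {\cite[Theorem~6.8]{LT}}]\label{LTthm}
There are $n_0$ and $\xi$, depending only on $s$, such that if $G$ has no $K_{s+1}$-subdivision, then every model of $K_n$ in $G$ with $n\geq n_0$ has an $(s-1)$-cover of size at most $\xi$.
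\end{theorem}

The original statement, also quoted in~\cite{LW3}, concerns a tangle of large order $\theta$ that controls a $K_h$-minor, where $h=\lfloor\frac32s(s+1)\rfloor$. It provides a set $Z$ of bounded size such that every other vertex lies strictly on the small side of a separation of $G-Z$ of order less than $s$. To obtain Theorem~\ref{LTthm}, take the separations of order less than $\theta$ whose first side misses a branch set. For $n\geq\max\{3\theta,h^2\}$ they form a tangle, which controls the $K_h$-minor obtained by merging branch sets in groups of $h$.

\begin{theorem}[Robertson and Seymour {\cite[(5.4)]{RS13}}]\label{link}
Let $S\subseteq V(G)$, and fix a model of $K_n$ in $G$ with $n\geq\frac32|S|$. Suppose that no separation $(A,B)$ of order less than $|S|$ has $S\subseteq A$ and $A$ disjoint from some branch set. Then for every partition of $S$ there are disjoint connected subgraphs of $G$, one for each part, each meeting $S$ exactly in that part.
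\end{theorem}

Let $S$ and $M$ be disjoint vertex sets with $G[M]$ connected. An \emph{$(S,M)$-separator} is a subset of $V(G)-M$ that meets every path from $S$ to $M$.

\begin{lemma}[\cite{Marx,CLL}]\label{important}
For every $k$ there is $I\subseteq V(G)-M$ with $|I|\leq k4^k$ such that the component of $G-I$ containing $M$ is disjoint from every minimal $(S,M)$-separator of size at most $k$.
\end{lemma}

This is the standard bound on important separators. Add a source adjacent to all of $S$, and let $I$ be the union of the at most $4^k$ important separators of size at most $k$ between the source and $M$. Every minimal separator of size at most $k$ lies within one of these together with its source side.

\begin{lemma}\label{clique}
There is $n$, depending only on $s$, such that if $(G,Y)$ is tight and $G$ has a $K_n$-minor, then $G$ contains a $K_{s+1}$-subdivision.
\end{lemma}

\begin{proof}
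Suppose that $G$ has no $K_{s+1}$-subdivision, and fix a model of $K_n$. Every set to which we apply $\beta$ has size bounded in terms of $s$, and we take $n$ much larger than this bound. For a set $Z$, put
\[
m=2^{|Z|}s^2,\qquad k=sm,\qquad f(Z)=|Z|+k+(k+1)k4^k.
\]
Start with $d=s-1$, and let $Z$ be the union of $Y$ and the cover given by Theorem~\ref{LTthm}. As long as there is a $(d-1)$-cover of size at most $f(Z)$, replace $Z$ by the union of that cover with $Y$, and decrease $d$ by one. We end with $d\geq1$ and a $d$-cover $Z\supseteq Y$ of bounded size such that no $(d-1)$-cover has size at most $f(Z)$.

Call $S\subseteq V(G)-Z$ \emph{free} if $\beta(Z\cup S')$ meets $S$ whenever $|S'|<|S|$.

\begin{claim}\label{grow}
If $S$ is free and $|S|\leq(m-1)d$, then there are a vertex $v\in\beta(Z)$ and a set $S_v$ of $d$ vertices outside $Z\cup S\cup\{v\}$ such that $v\notin\beta(Z\cup S_v)$ and $S\cup S_v$ is free.
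\end{claim}

\begin{proof}
Fix $k+1$ branch sets disjoint from $Z\cup S$. For each of them, $M$, let $I_M$ be given by Lemma~\ref{important} for $S$ and $M$ in $G-Z$. Let $Z'=Z\cup S\cup\bigcup_M I_M$. Since $|Z'|\leq f(Z)$, the set $Z'$ is not a $(d-1)$-cover. So some vertex $v\notin Z'$ satisfies
\begin{equation}\label{witness}
v\in\beta(Z'\cup R)\quad\text{whenever }|R|\leq d-1\text{ and }v\notin R.
\end{equation}
In particular $v\in\beta(Z)$. As $Z$ is a $d$-cover, there is a set $S_v$ with $|S_v|\leq d$, $v\notin S_v$ and $v\notin\beta(Z\cup S_v)$. By~\eqref{witness}, $|S_v|=d$ and $S_v\cap Z'=\emptyset$.

Suppose that $S\cup S_v$ is not free. Choose $S'\subseteq V(G)-Z$ with $|S'|<|S|+d\leq k$ such that $\beta(Z\cup S')$ misses $S\cup S_v$. By~\eqref{beta}, $\beta(Z\cup S')\subseteq\beta(Z\cup S_v)$. We may assume that every vertex of $S'$ has a neighbor in $\beta(Z\cup S')$, and hence $v\notin S'$.

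One of the fixed branch sets, $M$, misses $S'$. So $S'$ is an $(S,M)$-separator in $G-Z$, and it contains a minimal one, $S''$. Since $S$ is free, $|S''|\geq|S|$. Thus $R:=S'-S''$ has at most $d-1$ vertices. The set $\beta(Z'\cup R)$ lies in $\beta(Z\cup I_M)$, which misses $S''$ by the choice of $I_M$. Hence $\beta(Z'\cup R)$ misses $Z\cup S'$. Now \eqref{beta} and~\eqref{witness} give
\[
v\in\beta(Z'\cup R)\subseteq\beta(Z\cup S')\subseteq\beta(Z\cup S_v),
\]
a contradiction.
\end{proof}

Apply Claim~\ref{grow} $m$ times, starting from the empty set. We obtain vertices $v_1,\dots,v_m$ and corresponding disjoint sets $S_1,\dots,S_m$ whose union $S$ is free. Let $C_i$ be the component of $G-Z-S_i$ containing $v_i$. It is disjoint from $\beta(Z\cup S_i)$.

If some $u\in S$ were in $C_i$, then $\beta(Z\cup(S-u))\subseteq\beta(Z\cup S_i)$ would miss $S$, although $S$ is free. So $C_i$ is a component of $G-Z-S$. If $C_i=C_j$ with $i\neq j$, then $N(C_i)\subseteq Z$, contradicting $v_i\in\beta(Z)$. So the sets $C_i\cup S_i$ are pairwise disjoint.

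Each $C_i$ is a proper subset of $V(G)-Y$. By tightness and Menger's theorem, there is an $s$-fan with center $v_i$, with its ends in $Z\cup S_i$ and its other vertices in $C_i$. By the choice of $m$, some $s^2$ of these fans have the same set $Z_0$ of ends in $Z$.

Choose $s+1-|Z_0|$ of these fans. Each has $s-|Z_0|$ ends in $S$. Pair up these ends so that there is one pair for every two chosen fans, and complete this to a partition of $S$ by singletons. Since $S$ is free, Theorem~\ref{link} applies in $G-Z$. It gives disjoint paths joining the pairs, with no internal vertex in $S$. Such a path has its ends in two different sets $S_i$, so its interior lies in none of $C_1,\dots,C_m$. Lemma~\ref{assemble} now gives a contradiction.
\end{proof}

\subsection{Walls}

We use walls as in~\cite{KTW}. An \emph{$r$-wall} is a subdivision of the \emph{elementary $r$-wall}, a piece of the hexagonal lattice with $r$ horizontal and $r$ vertical paths. It has an outer cycle and four corners. The Flat Wall Theorem~\cite{RS13,KTW} includes the following statement; its disk drawing rules out the two paths mentioned at the end.

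\begin{theorem}[{\cite[Theorem~1.5]{KTW}}]\label{flat}
For every $n$ there is $\alpha$ such that for every $r$ there is $R$ with the following property. If $G$ has no $K_n$-minor and $W$ is an $R$-wall in $G$, then there are a set $A$ of at most $\alpha$ vertices, an $r$-wall $W'\subseteq W-A$, and a separation $(X,X')$ of $G-A$ such that $V(W')\subseteq X'$, the set $X\cap X'$ lies on the outer cycle of $W'$, and $G[X']$ has no two disjoint paths each joining diagonally opposite corners of $W'$.
\end{theorem}

In this situation, partition $M:=V(W')$ into the branch sets $(M_p:p\in[r]^2)$ of a model of the $r\times r$ grid. We let $M_{(i,j)}$ consist of the intersection of the $i$th vertical and $j$th horizontal paths, together with the interiors of the segments leading from it to the next intersections upwards and to the right. Call $p$ \emph{interior} if it is not on the boundary of the grid. For interior $p$, the set $M_p$ avoids the outer cycle and contains a path of $W$ between two vertices of degree $3$. Write $M(Q)=\bigcup_{p\in Q}M_p$, and let $\|\cdot\|$ be the maximum norm.

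\begin{lemma}\label{nojump}
If $p$ is interior and a path of $G-A$ with no internal vertex in $M$ joins $M_p$ to $M_q$, then $\|p-q\|\leq1$.
\end{lemma}

\begin{proof}
The path starts in $X'-X$ and has no internal vertex in $X\cap X'$, so it lies in $G[X']$. Suppose that $\|p-q\|\geq2$. By symmetry, we may assume that some column lies strictly between $p$ and $q$, with $p$ on its left, and that $q$ is not in the top row.

Consider the grid path that runs from the top right corner along the top row, down this column, and along the bottom row to the bottom left corner. It avoids $p$ and $q$. Deleting it leaves one component containing $p$ and the top left corner, and another containing $q$ and the bottom right corner. Together with the given path, this yields the two paths forbidden by Theorem~\ref{flat}.
\end{proof}

The next lemma implies Theorem~\ref{connected}.

\begin{lemma}\label{wall}
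There is an $(s-3)$-apex graph $H$ such that if $(G,Y)$ is tight and $G$ has an $H$-minor, then $G$ contains a $K_{s+1}$-subdivision.
\end{lemma}

\begin{proof}
Take $n$ from Lemma~\ref{clique} and $\alpha$ from Theorem~\ref{flat}, and let $m=2^{\alpha+s}s^2$. Let $r$ be so large that the interior of $[r]^2$ contains $s$ disjoint translates of the integer rectangle
\[
\Gamma=[0,(2s+5)(m+1)]\times[-s-2,\,s+5].
\]
Take $R$ from Theorem~\ref{flat}. To construct $H$, subdivide each edge of the elementary $R$-wall $s-3$ times. Then, for each $j\in[s-3]$, add a vertex adjacent to the $j$th subdivision vertex of every edge.

Let $G$ have an $H$-minor. All but the $s-3$ added vertices of $H$ have degree at most $3$. Hence $G$ contains an $R$-wall $W$ and disjoint connected sets $P_1,\dots,P_{s-3}$ outside $W$, such that every path of $W$ between two vertices of degree $3$ contains a neighbor of each $P_j$.

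By Lemma~\ref{clique} we may assume that $G$ has no $K_n$-minor. Take $A$ and $(M_p)$ as above. Each $P_j$ has a neighbor in $M_p$ for every interior $p$. After translating coordinates, $\Gamma$ consists of interior points and $M(\Gamma)\cap Y=\emptyset$. Add $Y$ to $A$. Then $|A|\leq\alpha+s$, the set $M(\Gamma)$ avoids $A$, and Lemma~\ref{nojump} still holds.

For $i\in[m]$, make the following definitions.
\begin{itemize}
\item Let $o_i=((2s+5)i,0)$ and choose $v_i\in M_{o_i}$.
\item Let $Q_i=\{p:\|p-o_i\|\leq s+1\}$ and $Q_i^-=\{p:\|p-o_i\|\leq s\}$.
\item Let $K_i$ be the union of $M(Q_i)$ and all components of $G-A-M$ with a neighbor in $M(Q_i^-)$.
\item For each of the three points $u=o_i+(x,s+2)$ with $x\in\{-1,0,1\}$, choose a vertex of $M_u$ with a neighbor in the branch set directly below. Let $T_i$ be the set of these three vertices.
\end{itemize}
By Lemma~\ref{nojump}, the sets $K_i\cup T_i$ are pairwise disjoint. Also, every vertex of $K_i$ outside $M(Q_i-Q_i^-)$ has all its neighbors in $K_i\cup A$.

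\begin{claim}\label{wallfan}
There is an $s$-fan with center $v_i$, with its ends in $T_i\cup A$ and its other vertices in $K_i$.
\end{claim}

\begin{proof}
Otherwise there is a set $S$ of at most $s-1$ vertices, with $v_i\notin S$, such that the component $C$ of $G[K_i\cup T_i\cup A]-S$ containing $v_i$ misses $T_i\cup A$. For some $j\in[s]$, the connected set $O:=M(\{p:\|p-o_i\|=j\})$ misses $S$.

Suppose that $C\cap O=\emptyset$. By Lemma~\ref{nojump}, $C$ meets only branch sets $M_p$ with $\|p-o_i\|<j$. Thus $N_G(C)\subseteq S$. But $C$ is a proper subset of $V(G)-Y$, which contradicts tightness. Hence $O\subseteq C$.

Each vertex of $T_i$, together with the branch sets in the column of $Q_i$ below it, forms a connected set that meets $O$. Since $C$ misses $T_i$, the set $S$ meets each of these three sets.

Each $P_\ell$ has a neighbor in $O$ and a neighbor in $M(\Gamma-Q_i)$. So it meets $A$, by Lemma~\ref{nojump}. Therefore there is a path from $O$ to $A$ within $K_i\cup A$ whose vertices after the first lie in $P_\ell$. Since $C$ misses $A$, the set $S$ meets $P_\ell$.

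We have found $3+(s-3)$ disjoint sets that all meet $S$, a contradiction.
\end{proof}

By the choice of $m$, some $s^2$ of these fans have the same set $Z_0$ of ends in $A$. Since $|T_i|=3$, we have $q:=s+1-|Z_0|\leq4$. Choose $q$ of these fans and number them from left to right. The $j$th has $q-1$ ends outside $Z_0$; let $u_{j1},u_{j2},\dots$ be the corresponding grid points, from left to right. For $q=1$ there is nothing to join. Otherwise, use the pairs
\begin{align*}
q=2:&\quad u_{11}u_{21};\\
q=3:&\quad u_{12}u_{21},\ u_{22}u_{31},\ u_{11}u_{32};\\
q=4:&\quad u_{13}u_{21},\ u_{22}u_{31},\ u_{33}u_{42},\ u_{12}u_{32},\ u_{11}u_{43},\ u_{23}u_{41}.
\end{align*}
Apart from $u_{23}u_{41}$, the pairs in each line are non-crossing and nested at most three deep. Join them by disjoint grid paths that go straight up, across in one of the rows $s+3,s+4,s+5$, and straight down. Join $u_{23}$ to $u_{41}$ by going right along row $s+2$, down the column just right of the second chosen square, right along row $-s-2$, up the column just left of the fourth chosen square, and right along row $s+2$.

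These grid paths are disjoint, lie in $\Gamma$, and avoid all the squares $Q_i$. No internal point of them has a branch set that meets any $T_i$. Their branch sets therefore contain the paths required by Lemma~\ref{assemble}.
\end{proof}

\section{Excluding an $(s-3)$-Apex Minor}\label{sec:depth}

Let $h:V(G)\to\NN_0$, and call $h(v)$ the \emph{depth} of $v$. Put
\[
U=\{v:h(v)\geq1\},\qquad D=\{v:h(v)\geq2\}.
\]
Vertices in $D$ are \emph{deep}, and all others are \emph{shallow}. For a component $Q$ of $G[U]$, let $A_Q=N(Q\cap D)-U$. We call $h$ a \emph{$k$-depth function} if:
\begin{itemize}
\item[(D1)] $|h(u)-h(v)|\leq1$ for every edge $uv$ of $G[U]$.
\item[(D2)] $e(X)\leq\frac{13}{4}|X|$ for every $X\subseteq U$.
\item[(D3)] $|A_Q|\leq s-4$ for every component $Q$ of $G[U]$.
\item[(D4)] $G$ has a tree-decomposition in which every bag has at most $k$ vertices of each depth, and every bag meeting a component $Q$ of $G[U]$ contains $A_Q$.
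\end{itemize}

We obtain such a function from two known results. A graph $J$ is \emph{$\kappa$-almost-embedded} if there is a set $A$ of at most $\kappa$ vertices with $J-A=J^0\cup J^1\cup\dots\cup J^m$, where $m\leq\kappa$ and the following hold.
\begin{itemize}
\item $J^0$ is embedded in a surface of Euler genus at most $\kappa$.
\item The \emph{vortices} $J^1,\dots,J^m$ are pairwise disjoint. There are disjoint closed disks $\Delta_1,\dots,\Delta_m$ in the surface such that $\Delta_i$ meets $J^0$ exactly in the vertices of $J^0\cap J^i$. These \emph{boundary vertices} $u_1,\dots,u_l$ lie on the boundary of $\Delta_i$ in this order.
\item $J^i$ has a path-decomposition whose bags, in order, contain $u_1,\dots,u_l$ respectively, and have size at most $\kappa$.
\end{itemize}
A vertex of $A$ is \emph{major} if it has a neighbor outside $A$ and outside all vortices. The following refinement of the Graph Minor Structure Theorem~\cite{RS16} is proved in the appendix of~\cite{DT}.

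\begin{theorem}[Dvo\v{r}\'ak and Thomas {\cite[Theorem~12]{DT}}]\label{DTthm}
For every $a\in\NN$ and every $a$-apex graph $H$ there is $\kappa$ with the following property. Every graph $G$ with no $H$-minor has a tree-decomposition $(T,(B_x))$ and, for each node $x$, a $\kappa$-almost-embedded graph $J_x\supseteq G[B_x]$ on $B_x$, such that the adhesion sets at $x$ are cliques of $J_x$, every triangle of $J_x^0$ bounds a $2$-cell face, and $J_x$ has at most $a-1$ major vertices.
\end{theorem}

\begin{theorem}[Dujmovi\'c, Morin and Wood~\cite{DMW}]\label{layered}
Every graph of Euler genus $g$ has an integer-valued function $\ell$ on its vertices, changing by at most $1$ along each edge, and a tree-decomposition in which $\ell$ takes each value at most $2g+3$ times on each bag.
\end{theorem}

\begin{lemma}\label{depth}
For every $(s-3)$-apex graph $H$ there is $k$ such that if $(G,Y)$ is tight and $G$ has no $H$-minor, then $G$ has a $k$-depth function that is zero on $Y$.
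\end{lemma}

\begin{proof}
Apply Theorem~\ref{DTthm}, and let $A_x$ be the set $A$ of $J_x$. For $xy\in E(T)$, let $V_{xy}$ be the set of vertices outside $B_x$ that lie in bags on the $y$-side of $T-xy$. We may assume that $V_{xy}\neq\emptyset$, since otherwise that side can be deleted. For fixed $x$ these sets are disjoint, and $N(V_{xy})\subseteq B_x\cap B_y$. If $|B_x\cap B_y|\leq s-1$, then by tightness $V_{xy}$ meets $Y$ or equals $V(G)-Y$. So at most $s$ adhesion sets at $x$ have size at most $s-1$.

Choose $F_x\subseteq V(J_x^0)$ to maximize $e(F_x)-\frac{13}{4}|F_x|$, counting edges of $J_x^0$. Euler's formula gives $e(F_x)\leq3|F_x|+3\kappa$, so $|F_x|\leq12\kappa$. By maximality, every set $X$ of vertices of $J_x^0-F_x$ spans at most $\frac{13}{4}|X|$ edges of $J_x^0$.

Call a vertex of $J_x^0$ a \emph{root} if it is a boundary vertex, or lies in $Y\cup F_x$, or lies in an adhesion set at $x$ of size at most $s-1$. If $J_x^0$ has at most four vertices, call all of them roots. The number of roots that are not boundary vertices is bounded.

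Form $J_x^*$ from $J_x^0$ by adding, for each vortex, a path through its boundary vertices in order, and then adding a vertex $\rho$ adjacent to all roots. The Euler genus $g$ of $J_x^*$ is bounded. To see this, draw each path in its disk together with a new vertex adjacent to all of the path. Join $\rho$ to these new vertices and to the remaining roots, at a cost of at most $2$ in Euler genus per edge. Then contract the new vertices into $\rho$.

Apply Theorem~\ref{layered} to $J_x^*$, and shift $\ell$ so that $\ell(\rho)=0$. Define $h(v)=\max\{0,|\ell(v)|-2\}$ for $v\in V(J_x^0)$, and $h(v)=0$ for all other $v\in B_x$. Thus the roots, and their neighbors in $J_x^0$, have depth $0$.

\begin{claim}
No vertex $v\in B_x$ of positive depth lies in an adhesion set at $x$.
\end{claim}

\begin{proof}
We argue as in~\cite{DT}. Suppose that $v$ lies in an adhesion set $S$. Since $v$ is not a root, $|S|\geq s$ and $v$ is in no vortex. As $S$ is a clique of $J_x$, the vertices of $S\cap A_x$ are major, so $|S-A_x|\geq4$. No neighbor of $v$ in $J_x^0$ is a boundary vertex, so $S-A_x$ is a clique of $J_x^0$. The four triangles of a $K_4$ in this clique bound faces, and these faces make up the whole surface. Hence $J_x^0=K_4$ and $v$ is a root, a contradiction.
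\end{proof}

So $h$ is well defined on $V(G)$, it is zero on $Y$, and each vertex of $U$ lies in just one bag. The graph $G[U]$ is a subgraph of the disjoint union of the graphs $J_x^0-F_x$. This gives (D1) and (D2). If a component $Q$ of $G[U]$ lies in $J_x^0$, then every neighbor of a deep vertex of $Q$ is in $U$ or is a major vertex of $J_x$. This gives (D3), and also $A_Q\subseteq A_x$.

For (D4), take the tree-decomposition of $J_x^*$ given by Theorem~\ref{layered}. In each bag, delete $\rho$, replace each boundary vertex by its bag in the vortex, and add $A_x$. The boundary vertices whose vortex bags contain a given vertex form a path in $J_x^*$, so the result is a tree-decomposition of $J_x$. Each bag has at most $2(2g+3)$ vertices of each positive depth, and at most $5(2g+3)\kappa+\kappa$ vertices of depth $0$. Each adhesion set at $x$ is a clique of $J_x$, so it lies in one of these bags. Joining the decompositions of the graphs $J_x$ at such bags gives (D4).
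\end{proof}

\section{Coloring with a Depth Function}\label{sec:color}

This section proves the following.

\begin{lemma}\label{color}
For all $t,k\in\NN$ and every graph $H$ there is $\eta$ with the following property. Let $G$ have no $H$-minor and no $K_{s-1,t}$ subgraph, let $h$ be a $k$-depth function of $G$, and let $Y$ be a set of at most $s-1$ vertices of depth $0$. Then $(G,Y)$ is $\eta$-extendable.
\end{lemma}

Fix such $G$, $h$ and $Y$, and a tree-decomposition $(T,(B_x))$ as in (D4). Put $\theta=\frac{13}{14}$, and define the \emph{weight} of $X\subseteq V(G)$ by
\[
w(X)=\sum_{v\in X}\theta^{h(v)}.
\]
Every bag has weight at most $k/(1-\theta)=14k$. Since $\theta^2>\frac12$, a set of weight at most $b$ has at most $2b$ vertices of depth at most $2$.

\subsection{Closed Sets}

For $X\subseteq V(G)$ and $S\subseteq D-X$, let $e_X(S)=e(S)+e(S,X\cap U)$. Call $X$ \emph{closed} if:
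\begin{itemize}
\item[(C1)] $A_Q\subseteq X$ for every component $Q$ of $G[U]$ that meets $X$.
\item[(C2)] $e_X(S)\leq\frac{15}{4}|S|$ for every $S\subseteq D-X$.
\end{itemize}
By (D2), the set $Y$ is closed. The next lemma is the reason for introducing weights.

\begin{lemma}\label{hull}
If $X$ satisfies (C1), then there is $S\subseteq D-X$ such that $X\cup S$ is closed and $w(S\cap K)\leq14\,w(N(K))$ for every union $K$ of components of $G-X$.
\end{lemma}

\begin{proof}
Choose $S\subseteq D-X$ to maximize $e_X(S)-\frac{15}{4}|S|$. For $S'\subseteq D-(X\cup S)$ we have $e_X(S\cup S')=e_X(S)+e_{X\cup S}(S')$, so $X\cup S$ satisfies (C2). Comparing $S$ with $S-S'$ shows that
\begin{equation}\label{dense}
\text{each $S'\subseteq S$ is incident with at least $\tfrac{15}{4}|S'|$ edges of $G[(X\cup S)\cap U]$.}
\end{equation}
If a component $Q$ of $G[U]$ misses $X$, then \eqref{dense} with $S'=S\cap Q$, together with (D2), shows that $S\cap Q=\emptyset$. So $X\cup S$ satisfies (C1).

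Given $K$, put $R=(S\cap K)\cup(N(K)\cap U)$. For $j\geq0$, apply \eqref{dense} to $S'=\{v\in S\cap K:h(v)\leq j\}$. The edges counted have both ends in $R$, and by (D1) both ends have depth at most $j+1$. So (D2) gives
\[
\tfrac{15}{4}\,|\{v\in S\cap K:h(v)\leq j\}|\leq\tfrac{13}{4}\,|\{v\in R:h(v)\leq j+1\}|.
\]
Multiply by $(1-\theta)\theta^j$ and sum over $j\geq0$. This yields
\[
\tfrac{15}{4}\,w(S\cap K)\leq\tfrac{13}{4}\,\theta^{-1}w(R)\leq\tfrac{14}{4}\bigl(w(S\cap K)+w(N(K))\bigr),
\]
which is the desired inequality.
\end{proof}

A vertex is \emph{$X$-heavy} if it is shallow, is not in $X$, and has at least $s-1$ neighbors in $X$.

\begin{lemma}\label{heavy}
Let $X$ be closed.
\begin{enumerate}
\item[(a)] If $v\notin X$ is shallow, then every neighbor of $v$ in $X$ has depth at most $2$.
\item[(b)] If $X'\subseteq X$ and $w(X')\leq b$, then at most $t(2b)^{s-1}$ $X$-heavy vertices have all their neighbors in $X$ lying in $X'$.
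\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $u\in X$ be a deep neighbor of $v$, lying in the component $Q$ of $G[U]$. By (C1), $v\notin A_Q$. So $v\in U$, and $h(u)\leq2$ by (D1).

(b) By (a), each such vertex has $s-1$ neighbors among the at most $2b$ vertices of $X'$ of depth at most $2$. Any $s-1$ vertices have fewer than $t$ common neighbors.
\end{proof}

\subsection{Stages}

\begin{lemma}\label{chain}
There are $b\in\NN$, depending only on $s,t,k$, and closed sets $Y=Y_0\subseteq Y_1\subseteq\cdots$, eventually equal to $V(G)$, such that for every $i\geq0$:
\begin{enumerate}
\item[(a)] every $Y_i$-heavy vertex is in $Y_{i+1}$;
\item[(b)] every component $K$ of $G-Y_i$ satisfies $w(N(K))\leq b$ and $w(K\cap Y_{i+1})\leq b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define
\[
b_0=15(28k+1)+s,\qquad r=2\bigl(b_0+t(2b_0)^{s-1}+1\bigr),\qquad b=14kr+14(b_0+14kr).
\]
We maintain the stronger bound $w(N(K))\leq b_0$, which holds for $i=0$. Suppose that $Y_i\neq V(G)$ has been constructed.

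Root $T$. For each component $K$ of $G-Y_i$, we choose a set $R_K$ of nodes. Assign each vertex of $N(K)$ to one node whose bag contains it, and call the total weight assigned to a set of nodes its \emph{load}. Repeatedly select a lowest node whose remaining subtree has load greater than $1$, and remove that subtree. This selects at most $b_0$ nodes. Next, select a node whose bag meets $K$. For each $Y_i$-heavy vertex in $K$, also select a node whose bag contains it; by Lemma~\ref{heavy}(b) there are at most $t(2b_0)^{s-1}$ such vertices.

Let $R_K$ be the closure of the set of selected nodes under taking lowest common ancestors. Then $|R_K|\leq r$, and every component of $T-R_K$ has load at most $1$ and at most two neighbors in $R_K$. Put
\[
X=Y_i\cup\bigcup_K\ \bigcup_{x\in R_K}(K\cap B_x).
\]

We check (C1) for $X$. Let $Q$ be a component of $G[U]$ that meets $X$. If $Q$ meets $Y_i$, then $A_Q\subseteq Y_i$. Otherwise $Q$ lies in one component $K$ of $G-Y_i$, and meets $B_x$ for some $x\in R_K$. Then $A_Q\subseteq B_x$ by (D4), and $A_Q\subseteq N(Q)\subseteq K\cup Y_i$. So again $A_Q\subseteq X$.

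Let $S$ be given by Lemma~\ref{hull}, and put $Y_{i+1}=X\cup S$. This set is closed, strictly contains $Y_i$, and satisfies (a). For each $K$ we have $w(K\cap X)\leq14kr$. Also $K-X$ is a union of components of $G-X$, with $N(K-X)\subseteq N(K)\cup(K\cap X)$. Hence
\[
w(K\cap Y_{i+1})\leq14kr+14(b_0+14kr)=b.
\]

It remains to restore the bound $b_0$. Let $K'\subseteq K$ be a component of $G-X$. It misses the bags of $R_K$, so the nodes whose bags meet $K'$ all lie in one component $T'$ of $T-R_K$. Every $u\in N(K')$ lies in a bag of $T'$. If $u$ also lies in a bag outside $T'$, then it lies in the bag of one of the at most two neighbors of $T'$. If not, then $u\in X-K$, so $u$ belongs to $N(K)$ and was assigned to a node of $T'$. Thus $w(N(K'))\leq28k+1$.

Finally, each component $K''$ of $G-Y_{i+1}$ lies in some such $K'$, and $N(K'')\subseteq N(K')\cup(S\cap K')$. So $w(N(K''))\leq15(28k+1)\leq b_0$.
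\end{proof}

\subsection{The Coloring}

\begin{proof}[Proof of Lemma~\ref{color}]
Fix lists of size at least $s$ and a coloring of $Y$. Take $b$ and $(Y_i)$ from Lemma~\ref{chain} and $\eta_0$ from Lemma~\ref{island}, and put $p=2b$. The \emph{stage} of a vertex is the least $i$ such that it lies in $Y_i$. We color the stages $1,2,\dots$ in order.

Whenever $j\equiv1\pmod p$ and $Y_j$ has just been colored, do the following for each component $K$ of $G-Y_j$. The set $N(K)$ has at most $p$ vertices of depth at most $2$. Choose colors $\gamma_1(K),\dots,\gamma_p(K)$, not necessarily distinct, that include the colors of all these vertices. For each $r\in[p]$, \emph{ban} the color $\gamma_r(K)$ at the shallow vertices of $K$ of stage $j+r$. In this way every shallow vertex of stage at least $2$ has exactly one banned color, which is determined before its stage begins.

At stage $i$, first color each shallow vertex $v$ of that stage from its list, as follows.
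\begin{itemize}
\item If $i=1$, avoid the colors of the at most $s-1$ neighbors of $v$ in $Y_0$.
\item If $i\geq2$ and $v$ is not $Y_{i-1}$-heavy, avoid the banned color and the colors of the at most $s-2$ neighbors of $v$ in $Y_{i-1}$.
\item If $i\geq2$ and $v$ is $Y_{i-1}$-heavy, avoid the banned color and the colors of the neighbors of $v$ in $Y_{i-2}$. There are at most $s-2$ such neighbors, by Lemma~\ref{chain}(a).
\end{itemize}

Now let $S$ be the set of deep vertices of stage $i$. Let $v\in S$ lie in the component $Q$ of $G[U]$. By (C1), $A_Q\subseteq Y_i$, so the vertices of $A_Q$, being shallow, are already colored. Delete from the list of $v$ the colors of its neighbors in $A_Q\cup(Y_{i-1}\cap U)$. By (D3), at least $4-d(v)$ colors remain, where $d(v)=|N(v)\cap Y_{i-1}\cap U|$. Since $Y_{i-1}$ satisfies (C2), Lemma~\ref{island} colors $G[S]$ from the remaining lists with clustering $\eta_0$. This completes stage $i$.

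Every deep vertex has a different color from all its neighbors of smaller stage, and from all its neighbors outside $U$. The three rules and Lemma~\ref{heavy}(a) therefore give the following.

\begin{claim}\label{edge}
Let $uv$ be a monochromatic edge, where $v$ has stage $i$ and $u$ has smaller stage. Then $i\geq2$, the vertex $v$ is $Y_{i-1}$-heavy, and $u$ has stage $i-1$ and depth at most $2$.
\end{claim}

In particular, no edge between $Y$ and $V(G)-Y$ is monochromatic. Let $M$ be a monochromatic component of $G-Y$, with color $\gamma$. Let $i\geq1$ be the least stage of a vertex of $M$.

\begin{claim}\label{short}
$M\subseteq Y_{i+2p-1}$.
\end{claim}

\begin{proof}
Let $j\in\{i,\dots,i+p-1\}$ satisfy $j\equiv1\pmod p$. Suppose that $M$ has a vertex outside $Y_{j+p}$, and let $K$ be the component of $G-Y_j$ containing it. Take a path in $M$ from this vertex to $Y_j$, with all vertices but the last in $K$. By Claim~\ref{edge}, its last vertex has depth at most $2$. So $\gamma=\gamma_r(K)$ for some $r\in[p]$.

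The path has an edge $uv$ with $u\in Y_{j+r-1}$ and $v\in K-Y_{j+r-1}$. By Claim~\ref{edge}, $v$ is shallow and has stage $j+r$. But then $\gamma$ was banned at $v$, a contradiction.
\end{proof}

\begin{claim}\label{light}
$w(M)\leq2pbq^{2p}$, where $q=t(4b)^{s-1}$.
\end{claim}

\begin{proof}
For $l\geq i-1$, let $\K_l$ be the set of components of $G-Y_l$ that meet $M$. Then $|\K_{i-1}|=1$. Let $l\geq i$ and $K'\in\K_l$. Since $M$ meets $Y_l$, some edge of $M$ joins $Y_l$ to $K'$. By Claim~\ref{edge}, its end in $K'$ is $Y_l$-heavy.

Let $K\in\K_{l-1}$ contain $K'$. The neighbors in $Y_l$ of any vertex of $K$ lie in $N(K)\cup(K\cap Y_l)$, which has weight at most $2b$. By Lemma~\ref{heavy}(b), $K$ contains at most $q$ members of $\K_l$. Hence $|\K_l|\leq q^{l-i+1}$.

The vertices of $M$ of stage $l+1$ lie in the sets $K\cap Y_{l+1}$ with $K\in\K_l$, so they have total weight at most $b|\K_l|$. By Claim~\ref{short}, it remains only to sum over $i-1\leq l\leq i+2p-2$.
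\end{proof}

So $M$ has at most $m:=4pbq^{2p}$ vertices of depth at most $2$. By Claim~\ref{edge}, each component of $G[M\cap D]$ lies within one stage, and so has at most $\eta_0$ vertices. If $M\subseteq D$, then $|M|\leq\eta_0$. Otherwise each such component has a vertex $u$ adjacent to a shallow vertex $v\in M$. As $u$ and $v$ have the same color, $v\in U$, and so $h(u)=2$ by (D1). In either case $|M|\leq m\eta_0$, and we may take $\eta=m\eta_0$.
\end{proof}

\section{Proofs of the Main Theorems}\label{sec:end}

Lemmas~\ref{depth} and~\ref{color} together give the following.

\begin{lemma}\label{core}
For all $s,t\in\NN$ with $s\geq4$ and every $(s-3)$-apex graph $H$, there is $\eta$ such that every tight pair $(G,Y)$, where $G$ has no $H$-minor and no $K_{s-1,t}$ subgraph, is $\eta$-extendable.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{main}]
If $s\leq3$, then every non-empty graph with no $K_{s+1}$-subdivision has a vertex of degree at most $s-1$~\cite{Dirac}, so greedy coloring gives clustering $1$.

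Let $s\geq4$, and let $(G,Y)$ be a tight pair such that $G$ has no $K_{s+1}$-subdivision. Then $G$ has no $H$-minor, where $H$ is the $(s-3)$-apex graph of Lemma~\ref{wall}. By Lemma~\ref{bipartite}(a), $G$ has no $K_{s-1,s^2}$ subgraph. By Lemma~\ref{core}, $(G,Y)$ is $\eta$-extendable for some $\eta$ depending only on $s$. Lemma~\ref{reduce} completes the proof.
\end{proof}

Corollary~\ref{hadwiger} follows, since a $K_{s+1}$-subdivision gives a $K_{s+1}$-minor.

\begin{proof}[Proof of Theorem~\ref{apex}]
Part (a) follows from Lemmas~\ref{core} and~\ref{reduce}. In part (b), Lemma~\ref{bipartite}(a) shows that the tight pairs have no $K_{s-1,s^2}$ subgraph, and the same two lemmas apply.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{classes}]
Necessity is proved in~\cite{DN}. Suppose that $\G$ contains neither $K_{s,m}$ nor $I_{s-1}+P_m$, where we may assume $m\geq3$. If $s\leq3$, then $I_{s-1}+P_m$ is planar. So $\G$ has bounded treewidth~\cite{RS5}, and this case is also proved in~\cite{DN}.

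If $s\geq4$, then $H:=I_{s-1}+P_m$ is $(s-3)$-apex, because $I_2+P_m$ is planar. By Lemma~\ref{bipartite}(b), if $(G,Y)$ is tight and $G\in\G$, then $G$ has no $K_{s-1,sm^2}$ subgraph. Apply Lemmas~\ref{core} and~\ref{reduce}.
\end{proof}

\end{document}
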